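\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\Mch}{M_{\rm ch}}
\newcommand{\Zap}{Z^{\rm app}}
\newcommand{\ws}{\mathsf s}
\newcommand{\wz}{\mathsf z}
\newcommand{\sD}{\mathsf D}
\newcommand{\bx}{\mathbf x}

\begin{document}

\title[Periodic Stars beyond the Chandrasekhar Limit]{Time-Periodic Solutions of\\ the Compressible Euler-Poisson Equations\\ with Mass beyond the Chandrasekhar Limit}
\author{Claude}
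\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Euler-Poisson equations for gaseous stars with the mass-critical exponent $\gamma=\frac43$. Below the Chandrasekhar mass, the energy prevents concentration, and spherically symmetric solutions exist globally. Above that mass, the energy can be negative, and a basic question is whether a star of negative energy has to collapse. We prove that it does not. For a sequence of masses decreasing to the Chandrasekhar mass, and for every negative value of the energy, we construct spherically symmetric stars that are exactly periodic in time and smooth up to a physical vacuum boundary. They never concentrate, disperse, or form shocks. No such solution exists at the mass-critical exponent in any higher dimension. The construction is a quasilinear small-divisor problem without an adjustable parameter. Its main step is to show that the amplitude of a high overtone moves the rotation number of the sound rays, by an amount that is determined by the curvature of the stellar surface and is large enough to remove all resonances.
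\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-gravitating isentropic gas in $\R^3$ obeys the compressible Euler-Poisson equations:
\begin{equation}\label{EP}
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho U)=0,\\
\partial_t(\rho U)+\operatorname{div}(\rho U\otimes U)+\nabla p+\rho\nabla\Phi=0,\\
\Delta\Phi=\rho,\qquad \Phi\to0\ \text{ as }|\bx|\to\infty.
\end{cases}
\end{equation}
Here $\rho$, $U$, and $\Phi$ are the density, velocity, and gravitational potential, and $p=a_0\rho^\gamma$. We take $\gamma=\frac43$ and normalize $a_0=\frac1{48}$. The mass, kinetic energy, and total energy are
\[
M=\int\rho\dd\bx,\qquad \mathcal K=\frac12\int\rho|U|^2\dd\bx,\qquad
E=\mathcal K+\int\Big(3p-\frac12|\nabla\Phi|^2\Big)\dd\bx .
\]
This exponent is mass-critical, since the symmetry
\begin{equation}\label{scal}
(\rho,U)(t,\bx)\longmapsto(\lambda^3\rho,\lambda^{1/2}U)(\lambda^{3/2}t,\lambda\bx)
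\end{equation}
preserves $M$ and multiplies $E$ by $\lambda$. The spherical equilibria, or Lane-Emden stars, form one orbit of \eqref{scal}. Their common mass is the Chandrasekhar mass $\Mch$ \cite{Cha}. Every nonnegative $\rho\in L^1\cap L^{4/3}$ satisfies the sharp inequality
\begin{equation}\label{HLS}
\frac12\int|\nabla\Phi|^2\dd\bx\le\Big(\frac M{\Mch}\Big)^{2/3}\int3p\dd\bx;
\end{equation}
see \cite{LY} and \cite[Theorem 3.1]{CCL}.

Below the threshold there is a global theory. Chen-He-Wang-Yuan \cite{CHWY} obtained global spherically symmetric finite-energy solutions with large data, under a restriction on the mass when $\gamma=\frac43$, and showed that no delta measure appears at the origin. Cheng-Cheng-Lin \cite{CCL} reached the full range $M<\Mch$ and proved that the support expands. White dwarfs are treated in \cite{CHLWW}. In \cite[Remark 2.5]{CHWY}, it is asked whether concentration occurs once the mass restriction is dropped.

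Above the threshold, particular solutions are known to collapse. These include the homologous stars of Goldreich-Weber \cite{GW,Mak92,FL} and the white dwarfs recently constructed by Chen-Lin \cite{CL}; see Guo-Had\v zi\'c-Jang \cite{GHJ} for $\gamma<\frac43$. Supercritical stars with $E\ge0$ may instead expand forever \cite{HJ}. The essential case is therefore that of a gravitationally bound star, $E<0$. By \eqref{HLS}, such a star has $M>\Mch$, so that it has no equilibrium to approach, and every homologous solution with $E<0$ collapses in finite time. Must every solution with $E<0$ do so? In dimension $n$, at the mass-critical exponent $\gamma=\frac{2(n-1)}n$, the virial identity reads
\begin{equation}\label{vir}
\frac12\frac{{\rm d}^2}{{\rm d}t^2}\int\rho|\bx|^2\dd\bx=(n-2)E+(4-n)\mathcal K
\end{equation}
({\it cf.} \cite{DLYY}). For $n\ge4$, it excludes global solutions with negative energy and finite moment of inertia. For $n=3$, the kinetic energy has the unfavorable sign, and we know of neither a proof nor a counterexample in the literature.

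The purpose of this paper is to show that the answer in three dimensions is negative. We construct classical solutions with $M>\Mch$ and $E<0$ that are periodic in time. The excess weight is carried by a standing sound wave that never steepens into a shock.

Radial pulsations have been studied since Eddington \cite{Edd}. Makino \cite{Mak15} and Jang \cite{Jan} constructed nonlinear solutions with a physical vacuum that follow the linear oscillations of a Lane-Emden star over finite time intervals. Shock-free periodic waves for planar flow with variable entropy and no gravity are the subject of Temple-Young \cite{TY}, whose approach is not used here. To obtain exact periodic solutions at $\gamma=\frac43$, four obstacles have to be removed:

\begin{enumerate}
\item[(i)] There is no parameter with which to adjust the linear frequencies. They are asymptotic to $j+\frac{11}4$, and hence asymptotically resonant. We determine the sign of the next term in their expansion. For an overtone of large frequency $k$, this excludes resonances with all harmonics of order at most $c_0k$; see Lemma \ref{nonres}.

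\item[(ii)] The small divisors are governed by the rotation number $\alpha$ of the sound rays, which can be varied only through the amplitude. The nonlinearity of a high overtone is concentrated near the surface. To leading order, the motion there is linearized by the hodograph transformation of Carrier-Greenspan \cite{CG}, and $\alpha$ does not move. We use a curved version of this transformation to compute the first correction, which is nonzero; see Lemma \ref{twist}.

\item[(iii)] Exact resonances with harmonics of order above $c_0k$ cannot be ruled out. The same transformation gives a bound on the linearized operator that is uniform in $k$. This bound implies that the motion of $\alpha$ detunes all such resonances; see Lemmas \ref{Vbound} and \ref{L2}.

\item[(iv)] The equation is quasilinear, is singular at the center and the surface, and has a zero frequency due to \eqref{scal}. We treat the mass and the characteristic coordinates as additional unknowns in a Nash-Moser iteration.
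\end{enumerate}

Several general tools come from earlier work on small divisors. These are the Lyapunov-Schmidt approach to periodic waves \cite{CW,BB}, the straightening of characteristics \cite{IPT}, the use of badly approximable frequencies \cite{Bam}, and approximate inverses \cite{Zeh}.

The main theorems are stated in \S2. Approximate solutions are built and estimated in \S3 and corrected in \S4, and the proofs are concluded in \S5. Appendix A contains the required facts on the linear pulsation operator.

We write $\T=\R/2\pi\Z$ and denote the norm of $C^s(\T^2)$ by $\|\cdot\|_s$. A function on $\T^2$ is called \emph{even} if it is even in each variable separately.

\section{Mathematical Problem and Main Theorems}

\begin{definition}\label{def}
A \emph{pulsating star} is a spherically symmetric solution of \eqref{EP}, defined for all $t\in\R$, with the following properties:
\begin{enumerate}
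\item[(i)] $\rho(t,\cdot)$ is positive exactly in a ball $\{|\bx|<R_b(t)\}$ whose boundary moves with the gas, and $R_b$ is smooth and positive.
\item[(ii)] $\rho^{1/3}$ and $U$ are $C^\infty$ on $\{|\bx|\le R_b(t)\}$. On the boundary, $\rho^{1/3}$ vanishes with nonzero normal derivative.
\item[(iii)] The solution is periodic in $t$, and $U\not\equiv0$.
\end{enumerate}
\end{definition}

\begin{theorem}[Main Theorem I: Pulsating stars beyond the Chandrasekhar mass]\label{main1}
Let $\gamma=\frac43$. There is a sequence of masses $M_i>\Mch$ with $M_i\to\Mch$ such that, for every $i$ and every $E<0$, system \eqref{EP} has a pulsating star of mass $M_i$ and energy $E$. Conversely, every pulsating star has $E<0$ and $M>\Mch$. Thus $\Mch$ is the infimum of the masses of pulsating stars.
\end{theorem}

\begin{remark}
For a pulsating star, the conserved quantities and fluxes in \eqref{EP} are $C^1$ on $\R\times\R^3$. It is therefore a global finite-energy solution in the sense of \cite[Definition 2.1]{CHWY}, with constant energy. Its density and radius are bounded for all time. Hence negative energy, however large in modulus, forces neither concentration nor any other singularity.
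\end{remark}

\begin{remark}
Theorem \ref{main1} concerns special data and masses close to $\Mch$. We make no claim on their stability, or on the fate of generic data of negative energy.
\end{remark}

Theorem \ref{main1} follows from a statement in Lagrangian variables. Write the Lane-Emden density as $S^6$, so that the sound speed is $S/6$ and $\Delta(S^2)+12S^6=0$. The radial function $S^2$ decreases to a simple zero at a finite radius \cite{Cha}. Let $x$ be the sound travel time from the center, and use \eqref{scal} to place the surface at $x=\pi$. The radius $R(x)$, the enclosed mass $4\pi m_0(x)$, and the gravity $g_0(x)$ satisfy
\begin{equation}\label{LE}
R'=\frac S6,\qquad S'=-g_0,\qquad g_0=\frac{m_0}{R^2},\qquad m_0'=\frac{R^2S^7}6 .
\end{equation}
Near the center, $S^2$ is a smooth function of $R^2$. At $x=\pi$, system \eqref{LE} is regular and is invariant under the reflection that changes the sign of $S$. Consequently, $R/\sin\frac x2$, $S/\cos\frac x2$, and $g_0/R$ extend to smooth, positive, even functions on $\T$. Set
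\[
D=R^4|S|^7,\qquad \cL=-D^{-1}\partial_x(D\,\partial_x),\qquad \varkappa=g_0(\pi)/R(\pi).
\]
All $L^2$ spaces below carry the weight $D$, while $L^1$ norms are unweighted.

As observed in \cite{Mak15}, $\cL$ behaves like a radial Laplacian in dimension $5$ at the center and in dimension $8$ at the surface. Write the points of $\mathbb S^{12}\subset\R^5\times\R^8$ as $(\mathbf e\sin\frac x2,\mathbf e'\cos\frac x2)$ with unit vectors $\mathbf e,\mathbf e'$. Then smooth even functions of $x$ are the smooth $O(5)\times O(8)$-invariant functions on $\mathbb S^{12}$, and $4\cL$ is a Laplacian with a smooth positive weight. On these functions, $\cL$ has simple eigenvalues $0=\lambda_0<\lambda_1<\cdots$. From now on, $k$ denotes one of the eigenfrequencies $\sqrt{\lambda_j}>0$, and
\begin{equation}\label{y}
\cL\varphi=k^2\varphi,\qquad\varphi(\pi)=1,\qquad y(t,x)=-\varkappa k^{-2}\varphi(x)\cos t .
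\end{equation}

Instead of varying the mass, we fix it at $\Mch$ and multiply the gravitational force by $1+\nu$. Let $r=R(x)\zeta(t,x)$ be the radius of the shell with label $x$ at the physical time $t/\omega$. Define
\[
J=\zeta^2\Big(\zeta+\frac{6R}S\zeta_x\Big),\quad \sigma=SJ^{-1/6},\quad u=\omega r_t,\quad
g=\frac{(1+\nu)m_0}{r^2},\quad c=\zeta^2J^{-7/6}.
\]
Then $\rho=\sigma^6$ and $cr_x=\sigma/6$, and the equations of mass and momentum become
\begin{equation}\label{Lag}
\omega\sigma_t+cu_x=-\frac{u\sigma}{3r},\qquad \omega u_t+c\sigma_x+g=0 .
\end{equation}
The first holds identically. The second, divided by $R$, is
\begin{equation}\label{F}
F(\zeta,\omega,\nu):=\omega^2\zeta_{tt}+\frac{g_0}R\Big(\frac{1+\nu}{\zeta^2}-\zeta^2J^{-4/3}\Big)+\frac S{8R}\,\zeta^2\big(J^{-4/3}\big)_x=0 .
\end{equation}
The operators $\frac RS\partial_x$ and $\frac SR\partial_x$ map even $C^{s+2}$ functions boundedly to even $C^s$ functions. Thus $F$ acts on smooth even functions on $\T^2$ that are close to $1$.

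\begin{theorem}[Main Theorem II: Nonlinear overtones]\label{main2}
For every sufficiently large eigenfrequency $k$, there are arbitrarily small $b>0$ for which \eqref{F} has an even solution $\zeta\in C^\infty(\T^2)$, with constants $\omega$ and $\nu$, such that
\[
\|\zeta-1-by\|_2+|\omega-k|+|\nu|\le C_k\,b^2 .
\]
\end{theorem}

\section{Construction and Uniform Estimates of Approximate Solutions}

We expand in the amplitude $b$ for fixed $k$, and then estimate the first coefficients as $k\to\infty$. Remainders $O(b^i)$ may depend on $k$. The symbols $\lesssim$ and $\sim$ are uniform in $k$, and $o(1)$ refers to $k\to\infty$. By Lemma \ref{eig},
\begin{equation}\label{asym}
\lambda_j=\Big(j+\frac{11}4\Big)^2+c_*+o(1)\quad\text{as }j\to\infty,\qquad c_*<0 .
\end{equation}
In particular, $k\equiv\frac34+o(1)$ modulo $1$.

\begin{lemma}[Absence of low resonances]\label{nonres}
There is $c_0>0$ such that, for large $k$, $lk\notin\Z$ for all integers $1\le l\le c_0k$, and $l^2k^2\ne\lambda_j$ for all $j$ and all integers $2\le l\le c_0k$.
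\end{lemma}

\begin{proof}
Modulo $\frac14\Z$, \eqref{asym} gives $lk\equiv l(c_*+o(1))/(2k)$. If $\sqrt{\lambda_j}=lk$, it also gives $lk\equiv(c_*+o(1))/(2lk)$. For small $c_0$, the first of these numbers is nonzero and has modulus less than $\frac14$. The same is true of their difference when $l\ge2$.
\end{proof}

The characteristic fields of \eqref{F} are $X_\pm=\omega\partial_t\pm c\,\partial_x$. We look for a first integral of $X_+$ of the form
\[
\theta=x-\frac t\alpha+\beta(t,x),\qquad \beta\in C^\infty(\T^2),\quad\beta(-t,-x)=-\beta(t,x).
\]
Let $\Pi$ be the orthogonal projection onto the span of $1$ and $y$. For given $\alpha$ and $b$, consider the following system for $Z=(\zeta,\beta,\omega,\nu,\mu)$, with $\zeta$ even and $\mu\in\R$:
\begin{equation}\label{ext}
\cF(Z):=\big(F(\zeta,\omega,\nu)-\mu y,\ \ G,\ \ \Pi(\zeta-1)-by\big)=0,\qquad G:=X_+\theta .
\end{equation}
A solution with $\mu=0$ solves \eqref{F}. For $b=0$ and $\alpha=k$, there is the solution $Z_*=(1,0,k,0,0)$. A subscript $i\ge1$ on a quantity depending on $b$ denotes its coefficient of $b^i$.

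\begin{lemma}[Approximate solutions]\label{formal}
Let $4\le K\le c_0k-1$ and $\alpha=k+ab^2$. There is a polynomial $\Zap=Z_*+\sum_{i=1}^Kb^iZ_i$ such that $\cF(\Zap)=O(b^{K+1})$ in every $C^s$ norm, locally uniformly in $a$. The functions $\zeta_i$ and $\beta_i$ contain only time harmonics $l$ with $|l|\le i$ and $l\equiv i\pmod 2$. Moreover, $\zeta_1=y$ and $\omega_1=\nu_1=0$, the quantities $\zeta_2,\beta_1,\beta_2,\nu_2,\omega_2-a$ are independent of $a$, and
\begin{equation}\label{mu}
\mu=-2k(a-a_k)b^3+O(b^4)
\end{equation}
for a number $a_k$ depending only on $k$.
\end{lemma}

\begin{proof}
The derivative $\cF'(Z_*)$ sends $(h,\dot\beta,\dot\omega,\dot\nu,\dot\mu)$ to
\[
\Big((k^2\partial_t^2+\cL)h+\dot\nu\frac{g_0}R-\dot\mu y,\ \ (k\partial_t+\partial_x)\dot\beta-\frac{\dot\omega}k+c'[h],\ \ \Pi h\Big),
\]
where $c'[h]$ is the variation of $c$. By Lemma \ref{nonres}, this map is bijective on trigonometric polynomials in $t$ of degree at most $K+1$ with smooth coefficients and the prescribed parities. Indeed, $\dot\nu$ and $\dot\mu$ remove the components of the first equation along $1$ and $y$, and $\dot\omega$ removes the mean of the second. Hence the $Z_i$ are determined recursively. They are polynomials in $a$, and the statement on harmonics follows by induction, with $\omega_i=\nu_i=0$ for odd $i$ and $\mu_i=0$ for even $i$. At first order, $\zeta_1=y$ and $\mu_1=0$. At second order, $a$ and $\omega_2$ occur only through the constant $(a-\omega_2)/k$ in $G$. At third order, the only known term of $F$ that depends on $a$ is $-2k\omega_2y$. This gives \eqref{mu}.
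\end{proof}

We next simplify $L:=\partial_\zeta F$ at an arbitrary $Z$ near $Z_*$. Let $\beta^{\rm e}$ and $\beta^{\rm o}$ be the even and odd parts of $\beta$ in $x$. The map
\[
(t,x)\longmapsto(\tau,\xi)=(t-\alpha\beta^{\rm e},\ x+\beta^{\rm o})
\]
is a diffeomorphism of $\T^2$ commuting with both reflections, and $\theta=\xi-\tau/\alpha$. Let $\mathcal J$ be its Jacobian, and set
\[
\partial_\pm=\alpha\partial_\tau\pm\partial_\xi,\qquad n_\pm=\frac{X_\pm\tau}\alpha,\qquad N=n_+n_-,\qquad
e^{2\phi}=\frac{D(x)\zeta^2N}{D(\xi)\mathcal J}.
\]
The function $\phi$ is smooth and even, since $\xi-x$ vanishes at $x=0$ and $x=\pi$. We write $\Box=\alpha^2\partial_\tau^2+\cL$ and $\Box_0=k^2\partial_\tau^2+\cL$, where $\cL$ now acts in $\xi$.

\begin{lemma}[Normal form]\label{normal}
We have $X_+=n_+\partial_++G\partial_\xi$ and $L=\tilde L+\mathcal E$, where
\begin{gather}
\tilde Lh=\zeta Ne^{-\phi}\,(\Box+V)\big(e^\phi h/\zeta\big),\label{Lt}\\
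V=q-\Box\phi-\partial_+\phi\,\partial_-\phi,\qquad q=\frac{3\omega^2\zeta_{tt}-2F}{N\zeta}.\label{V}
\end{gather}
If $h$ is even in $x$ and $\|Z\|_4$ is bounded, then $\|\mathcal Eh\|_0\le C\|G\|_1\|h\|_2$. In addition, $N/\mathcal J=\omega c/\alpha$ up to terms that are multiples of $G(t,\pm x)$.
\end{lemma}

\begin{proof}
The formula for $X_+$ follows from $X_+\xi=n_++G$. By reflection, $X_-=n_-\partial_--G(t,-x)\partial_\xi$. Computing $X_+\wedge X_-$ in both coordinate systems gives the last assertion.

Equation \eqref{F} is the Euler-Lagrange equation of
\[
\iint\Big(\frac{\omega^2}2\zeta_t^2-\frac{S^2}{16R^2}J^{-1/3}+\frac{(1+\nu)g_0}{R\zeta}\Big)D\dd x\dd t .
\]
Thus $L$ is formally symmetric, and it equals $\omega^2\partial_t^2-D^{-1}\partial_x(Dc^2\partial_x)$ plus a multiplication operator. Since $F-\omega^2\zeta_{tt}$ is homogeneous of degree $-2$ in $\zeta$, we have $L\zeta=3\omega^2\zeta_{tt}-2F$. Therefore
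\[
\zeta^{-1}L(\zeta H)=\frac1{D\zeta^2}\operatorname{div}\big(D\zeta^2\mathsf A\nabla H\big)+NqH,
\]
where $\mathsf A$ is the symmetric product of $X_+$ and $X_-$. Define $\tilde L$ by replacing $X_\pm$ with $n_\pm\partial_\pm$. In the coordinates $(\tau,\xi)$, the divergence term becomes
\[
N\big(\Box H+2\alpha^2\phi_\tau H_\tau-2\phi_\xi H_\xi\big),
\]
and conjugation by $e^\phi$ yields \eqref{Lt}--\eqref{V}. The replacement changes $\mathsf A\nabla H$ by a vector field of $C^1$ norm at most $C\|G\|_1\|H\|_2$. Its $x$-component is odd in $x$, which compensates for the poles of $D'/D$. This proves the bound on $\mathcal E$.
\end{proof}

In the rest of this section, all quantities are evaluated at $\Zap$. For $x\in[0,2\pi]$, introduce the weights
\begin{gather*}
\ws=1+k|x-\pi|,\qquad \wz=1+k\min\{x,2\pi-x\},\qquad w=\ws^{-7/2}(k/\wz)^2,\\
w_J=\frac{w\wz}{k\ws},\qquad w_\Lambda=k^{-2}\ws^{-5/2}+k^{-7/2},\qquad w_V=\ws^{-1}+\wz^{-1}.
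\end{gather*}
They satisfy
\[
k^{-7/2}\lesssim w\lesssim\ws^{-7/2}+k^{-3/2},\qquad k^{-2}w\lesssim w_J\lesssim\ws^{-9/2}+k^{-7/2},\qquad w_J\lesssim w .
\]
For a weight $W$, we write $h\in[W]$ if $|\partial_t^i\partial_x^jh|\le C_{ij}k^jW$ for all $i,j$, with $C_{ij}$ independent of $k$. If $h$ depends on $b$, then $h\in[W]$ means that $h|_{b=0}=0$ and $h_1,h_2\in[W]$. These classes multiply in the obvious way. Taylor's formula at $x=0,\pi$ shows that
\begin{equation}\label{div}
h\in[W]\text{ odd in }x\quad\Longrightarrow\quad \frac RSh\in[W\wz/\ws],\quad\frac SRh\in[W\ws/\wz],\quad\frac{D'}Dh\in[kw_VW].
\end{equation}
In particular, $\cL h\in[k^2W]$ if $h\in[W]$ is even in $x$.

\begin{lemma}[Lagrangian estimates]\label{lag}
We have $\zeta-1\in[k^{-2}w]$, $\ J-1,\,c-1\in[w_J]$, and $|\nu_2|\lesssim k^{-7}$.
\end{lemma}

\begin{proof}
Lemma \ref{ode}(a) gives $\zeta_1\in[k^{-2}w]$, so that $J_1\in[w_J]$ by \eqref{div}. At second order, \eqref{F} reads
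\[
(k^2\partial_t^2+\cL)\zeta_2+\nu_2\frac{g_0}R=h .
\]
Here $h$ is a combination of $\frac{g_0}RH$, $\frac SR\partial_xH$, and $\zeta_1\frac SR\partial_xJ_1$, with $H$ quadratic in $(\zeta_1,J_1)$. Thus $h\in[ww_J]$. Since $\|w_J\|_{L^1}\lesssim k^{-1}$, Lemma \ref{ode}(b) puts the second harmonic of $\zeta_2$ in $[k^{-2}w]$.

It remains to consider the time average $\bar\zeta_2$. Integration against $D$ gives $|\nu_2|\lesssim\int Dww_J\dd x\lesssim k^{-8}\log k$. We have $|h|\lesssim\ws^{-8}$ on $[\frac\pi2,\pi]$ and $|h|\lesssim k^{-5}\wz^{-3}$ on $[0,\frac\pi2]$. Integrating the equation for $(D\bar\zeta_2')'$ from the nearer endpoint, we obtain $|\bar\zeta_2'|\lesssim k^{-1}\ws^{-6}+k^{-6}$. Since $\int D\bar\zeta_2\dd x=0$,
\[
|\bar\zeta_2|\lesssim k^{-2}\ws^{-5}+k^{-6}\lesssim k^{-2}w .
\]
Elliptic estimates on balls of radius $1/k$ in $\mathbb S^{12}$ bound the derivatives. The claims on $J$ and $c$ now follow from \eqref{div}.
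\end{proof}

Lemma \ref{lag} alone would give only $V\in[k^2]$. The next lemma gains the factor $k^2$.

\begin{lemma}[Uniform bound on the potential]\label{Vbound}
In the coordinates $(\tau,\xi)$, $V\in[w_V]$. The coefficients $V_1$ and $V_2$ are independent of $a$, and $V_1$ is a function of $\xi$ times $\cos\tau$.
\end{lemma}

\begin{proof}
Identities in this proof hold modulo $O(b^3)$.

1. \emph{Hodograph coordinates.} On $(0,2\pi)$, the function $S$ is strictly decreasing, and \eqref{Lag} remains valid by reflection. Fix a smooth cutoff $\chi(x)$ that is even about $\pi$, equals $1$ for $|x-\pi|\le1$, and vanishes for $|x-\pi|\ge2$. Define
\[
\hat\xi=x+\chi\,\big(S^{-1}(\sigma)-x\big),\qquad\hat\tau=t+\chi\frac{\omega u}g,\qquad
\Lambda=X_+\Big(\hat\xi-\frac{\hat\tau}\omega\Big),\qquad\psi=\frac12\log\frac{D(x)\zeta^2c}{D(\hat\xi)} .
\]
We claim that
\begin{equation}\label{Lam}
\Lambda,\ \psi\in[w_\Lambda].
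\end{equation}
On the support of $\chi$, Lemma \ref{lag} gives
\begin{equation}\label{hat}
u,\ \sigma-S,\ \hat\xi-x\in[k^{-1}\ws^{-7/2}],\qquad\hat\tau-t\in[\ws^{-7/2}].
\end{equation}
For $|x-\pi|\ge1$, we have $\ws\sim k$, and \eqref{hat} and Lemma \ref{lag} directly yield $\Lambda,\psi\in[k^{-7/2}]$.

Let $|x-\pi|\le1$. Then $\sigma=S(\hat\xi)$ and $D\zeta^2c=r^4|\sigma|^7$, so that
\begin{equation}\label{psi}
\psi=2\log\big(r/R(\hat\xi)\big).
\end{equation}
Since $R'\in[\ws/k]$ and $m_0'\in[(\ws/k)^7]$, it follows from \eqref{hat} that
\begin{equation}\label{rt}
\tilde r:=r-R(\hat\xi)\in[k^{-2}\ws^{-5/2}],\qquad m_0(\hat\xi)-m_0(x),\ \ u\sigma^7\in[k^{-9/2}].
\end{equation}
By \eqref{LE} and \eqref{Lag},
\[
X_+(u+\sigma)=-g-\frac{u\sigma}{3r},\quad X_+r=u+\frac\sigma6,\quad X_+m_0=\frac{r^2\sigma^7}6,\quad X_+\sigma=-g_0(\hat\xi)X_+\hat\xi .
\]
When these are inserted into $X_+(u/g)$, the two terms $u\sigma/(3gr)$ cancel, and we obtain
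\begin{equation}\label{key}
\Lambda=\Big(1-\frac{g_0(\hat\xi)}g\Big)X_+\hat\xi-\frac{2u^2}{gr}+\frac{ur^2\sigma^7}{6gm_0},\qquad
\frac{g_0(\hat\xi)}g=\frac{m_0(\hat\xi)\,e^\psi}{(1+\nu)m_0(x)} .
\end{equation}
Now \eqref{Lam} follows from \eqref{hat}--\eqref{key} and the bound on $\nu_2$.

2. \emph{Comparison with the characteristic coordinates.} Set $\Theta=\hat\xi-\hat\tau/\alpha-\theta$ and $\varsigma=(a-\omega_2)/k$. Then $\Theta$ is periodic, has mean zero by parity, and satisfies
\begin{equation}\label{Th}
X_+\Theta=\Lambda+\varsigma b^2 .
\end{equation}
That is,
\[
(k\partial_t+\partial_x)\Theta_1=\Lambda_1,\qquad(k\partial_t+\partial_x)\Theta_2=\Lambda_2-c_1\partial_x\Theta_1+\varsigma .
\]
Only the time harmonics $|l|\le2$ occur, and $k$ and $2k$ stay away from $\Z$. Solving these periodic ordinary differential equations bounds each harmonic by the $L^1$ norm of its source. Since $\|w_\Lambda\|_{L^1}\lesssim k^{-3}$ and $w_\Lambda\lesssim k^{-2}$, we find in turn that $\Theta_1\in[k^{-3}]$, $c_1\partial_x\Theta_1\in[w_\Lambda]$, $|\varsigma|\lesssim k^{-3}$, and $\Theta_2\in[k^{-3}]$. The odd and even parts of $\Theta$ in $x$ give
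\begin{equation}\label{close}
\Xi:=\hat\xi-\xi\in[k^{-3}],\qquad\hat\tau-\tau\in[k^{-2}].
\end{equation}

3. \emph{The potential.} By \eqref{hat} and \eqref{close}, $\tau_1\in[1]$ and $\xi_1\in[k^{-1}]$. Re-expansion in the coordinates $(\tau,\xi)$ leaves $h_1$ unchanged and replaces $h_2$ by $h_2-\tau_1\partial_th_1-\xi_1\partial_xh_1$. Hence it preserves each class $[W]$. From now on, all coefficients are taken in these coordinates. Lemma \ref{normal} and \eqref{div} give
\begin{equation}\label{phi}
2\phi=\log\frac{D(\xi+\Xi)}{D(\xi)}+2\psi-\varsigma b^2,\qquad
2\phi-\frac{D'}D\Xi-2\psi+\varsigma b^2\in[k^{-4}].
\end{equation}
Thus $\phi\in[k^{-2}w_V]$. Since $N_1\in[1]$, we also have $q\in[w]\subset[w_V]$. The bound on $V$ follows from \eqref{V}, and the remaining assertions from Lemma \ref{formal}.
\end{proof}

\begin{lemma}[Nonvanishing twist]\label{twist}
As $k\to\infty$,
\[
k^2a_k\longrightarrow\frac{48^2\varkappa}{2\pi\,\Gamma(7/2)^2}\Big(\frac8{693}-\frac1{672}\Big)>0 .
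\]
\end{lemma}

\begin{proof}
Take $a=a_k$, so that $F=O(b^4)$. Let $\sD$, $f$, and $A$ be as in Lemma \ref{ode}, and set
\[
v=\varphi(\xi)\sin\tau,\qquad Q=k^2v_\tau^2-v_\xi^2,\qquad\langle h\rangle=\frac1{4\pi}\iint_{\T^2}h\dd\tau\dd\xi .
\]
On Taylor coefficients, $\partial_\pm$ stands for $k\partial_\tau\pm\partial_\xi$. We have $\sD w^2\lesssim1$ and $\langle\sD v^2\rangle\to\pi A/4$.

1. \emph{A solvability condition.} Differentiation in $t$ gives $L\zeta_t=O(b^4)$. By Lemma \ref{normal}, $Y=e^\phi\zeta_t/\zeta$ satisfies $(\Box+V)Y=O(b^4)$. Here $Y_1=\varkappa k^{-2}v$, and
\[
\Box_0Y_2=-V_1Y_1,\qquad\Box_0Y_3=2ka_kY_1-V_1Y_2-V_2Y_1 .
\]
As $Y$ is odd in $\tau$, $Y_2$ is a function of $\xi$ times $\sin2\tau$. Since $\|w_V\|_{L^1}\lesssim k^{-1}\log k$, Lemma \ref{ode}(b) gives $Y_2\in[k^{-4}w\log k]$. Testing the second equation with $v$ therefore yields
\[
2ka_k\langle\sD v^2\rangle=\langle\sD V_2v^2\rangle+o(k^{-1}).
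\]
We insert \eqref{V} and \eqref{phi}, and use $\Box_0(v^2)=2Q$ and $\partial_+\phi_1\partial_-\phi_1\in[k^{-2}]$, to obtain
\begin{equation}\label{solv}
2ka_k\langle\sD v^2\rangle=\langle\sD q_2v^2\rangle-2\langle\sD\psi_2Q\rangle-\langle\sD'\,\Xi_2Q\rangle+o(k^{-1}).
\end{equation}
The equation $\Box_0v=0$ implies that $\partial_+\big(\sD(\partial_-v)^2\big)=\sD'Q$. Since $\sD'Q$ is odd in $\xi$, we may replace $\Xi_2$ by $\Theta_2$ in \eqref{solv}. By \eqref{Th}, $\partial_+\Theta_2$ equals $(\Lambda/n_+)_2$ minus its mean. Hence
\begin{equation}\label{dual}
-\langle\sD'\,\Xi_2Q\rangle=\big\langle\big(\sD(\partial_-v)^2-e_k\big)(\Lambda/n_+)_2\big\rangle,
\end{equation}
where $e_k$ is the mean of $\sD(\partial_-v)^2$ over $\T^2$. By Lemma \ref{ode}(a), $k^{-2}e_k\to A/2$.

2. \emph{Limits at the surface.} Put $\eta=k(\pi-\xi)$ and $g_*=g_0(\pi)$. In this step, all limits and bounds are local in $(\tau,\eta)\in\T\times\R$. Families in $[1]$ are precompact in $C^\infty_{\rm loc}$ in these variables. We have
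\[
v\to v_\infty=f(\eta)\sin\tau,\qquad k^{-2}Q\to Q_\infty=(\partial_\tau v_\infty)^2-(\partial_\eta v_\infty)^2 .
\]
From $u=\omega re^{-\phi}Y$ and the bounds on $Y_2$, $\phi$, and $\tilde r$, we see that $ku_1\to g_*v_\infty$ and $ku_2\to0$. Since $t=\hat\tau-\omega u/g$, \eqref{close} gives $t_1\to-v_\infty$. Using $1/n_\pm=\partial_\pm t/\omega$, we have, modulo $O(b^3)$,
\begin{gather*}
q=\frac3{2\omega r}\big(\partial_+u\,\partial_-t+\partial_-u\,\partial_+t\big),\\
\partial_+\tilde r=\Big(u+\frac\sigma6\Big)\Big(\frac{\partial_+\hat\tau}\omega-\partial_+\frac ug\Big)-\frac\sigma6\,\partial_+\hat\xi .
\end{gather*}
The first identity shows that $q_2\to-3\varkappa Q_\infty$. In the second, $S(\xi)=O(k^{-1})$ and $\sigma-S(\xi)\in[k^{-3}]$, while $\partial_+\hat\tau/\omega-1$, $\partial_+\hat\xi-1$, and $g-g_0(\xi)$ belong to $[k^{-2}]$. Thus
\[
\partial_+\Big(\tilde r_2+\frac{u_1^2}{2g_*}\Big)=o(k^{-1}).
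\]
Every subsequential limit of $k^2(\tilde r_2+u_1^2/(2g_*))$ is therefore constant along the lines $\tau+\eta={\rm const}$. By \eqref{rt}, it decays as $|\eta|\to\infty$, so it is zero. Finally, $X_+\hat\xi/n_+=\partial_+\hat\xi$. We conclude from \eqref{psi}--\eqref{key} that
\[
k^2\psi_2\to-\varkappa v_\infty^2,\qquad k^2(\Lambda/n_+)_2\to\varkappa v_\infty^2-2\varkappa v_\infty^2=-\varkappa v_\infty^2 .
\]

3. \emph{Evaluation.} The first two integrands on the right of \eqref{solv}, and the integrand on the right of \eqref{dual}, are bounded by $C(\ws^{-5/2}+k^{-3/2})$. After multiplication by $k$, the term $k^{-3/2}$ contributes $o(1)$, and dominated convergence applies in the variable $\eta$. Multiplying $f''+7f'/\eta+f=0$ by $\eta^7f^3$ gives
\[
\int_0^\infty\eta^7f^4\dd\eta=3\int_0^\infty\eta^7f^2f'^2\dd\eta .
\]
The averages of $v_\infty^2(\partial_\tau v_\infty)^2$ and $v_\infty^2(\partial_\eta v_\infty)^2$ in $\tau$ are $\frac18f^4$ and $\frac38f^2f'^2$, and the mixed product has average zero. Thus $|\eta|^7v_\infty^2Q_\infty$ has integral zero, so that the terms with $q_2$ and $\psi_2$ in \eqref{solv} are $o(k^{-1})$. The term \eqref{dual} then gives
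\[
\frac{\pi A}2\lim_{k\to\infty}k^2a_k=\frac\varkappa4\Big(A\int_0^\infty f^2\dd\eta-\int_0^\infty\eta^7f^4\dd\eta\Big).
\]
The lemma follows from \eqref{bessel}.
\end{proof}

\section{Existence of Time-Periodic Solutions}

We now solve \eqref{ext} exactly. The order $K$ will be an absolute constant. Next, $k$ is fixed large, and then $\ve>0$ is taken small. Constants $C$ and $C_s$ may depend on $k$ unless stated otherwise. We let
\begin{equation}\label{range}
k+\ve\le\alpha\le k+2\ve,\qquad b\in I_\ve:=\{b>0:\ \ve/2\le a_kb^2\le4\ve\},\qquad a=\frac{\alpha-k}{b^2}.
\end{equation}
Then $a\in[a_k/4,4a_k]$, and $b^2\lesssim k^2\ve$ by Lemma \ref{twist}.

\subsection{Small divisors}

\begin{lemma}[Choice of the rotation number]\label{arith}
There is $\alpha\in[k+\ve,k+2\ve]$ such that
\begin{equation}\label{dio}
|\lambda_j-\alpha^2l^2|\ge k^{5/2}\ve\quad(l\ge2,\ j\ge0),\qquad|\alpha l-j|\ge\frac{\ve^2}{256\,l}\quad(l\ge1,\ j\in\Z).
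\end{equation}
\end{lemma}

\begin{proof}
1. For fixed $(l,j)$, the first inequality fails on a relatively open subinterval of $[k+\ve,k+2\ve]$ of length at most $k^{3/2}\ve/l^2$. If $\lambda_j=l^2k^2$, then $l>c_0k$ by Lemma \ref{nonres}. In this case, $|\lambda_j-\alpha^2l^2|\ge2c_0^2k^3\ve$, and the subinterval is empty. If $\lambda_j\ne l^2k^2$, it is empty for small $\ve$. Thus, for any fixed $l_1$ and small $\ve$, only $l>l_1$ contributes. Each $l\le1/\ve$ contributes at most four subintervals, by \eqref{asym}. For large $l_1$, their total length is at most $\ve/2$. Hence there is a closed interval $I$ of length $\ve^2/10$ on which the first inequality holds for $2\le l\le1/\ve$.

2. We use the nested interval construction of badly approximable numbers \cite{Sch}. Start from the dilate $I_0=4I$. Distinct fractions $j/l$ with $l^2\le1/(4|I_n|)$ are at least $4|I_n|$ apart, so at most one of them is within $|I_n|$ of $I_n$. One of the two outer quarters of $I_n$ is then at distance at least $|I_n|/4$ from all of them. Call it $I_{n+1}$, and let $4\alpha$ be the common point of all $I_n$. Considering the first $n$ for which $l^2\le1/(4|I_n|)$, we obtain
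\[
\Big|4\alpha-\frac jl\Big|\ge\min\Big\{\frac{\ve^2}{10},\frac1{64l^2}\Big\}\qquad(l\ge1,\ j\in\Z).
\]
This gives the second inequality. For $l>1/\ve$, it also gives $|\alpha^2l^2-(j+\frac{11}4)^2|\ge k/256$. By \eqref{asym}, $|\lambda_j-\alpha^2l^2|\ge1$ for these $l$.
\end{proof}

We fix such an $\alpha$, which does not depend on $b\in I_\ve$.

\begin{lemma}[Resolvent estimate]\label{L2}
Let $V$ be real, smooth, and even, with $V=bV_1+b^2V_2+O(b^3)$ in $C^{10}$. Then $\Box+\Pi+V$ has an inverse $\mathcal R$ on even functions, and
\begin{equation}\label{tame}
\|\mathcal Rh\|_s\le C_s\,\ve^{-s-10}\big(\|h\|_{s+20}+\|V\|_{s+20}\|h\|_0\big)\qquad(s\ge0).
\end{equation}
\end{lemma}

\begin{proof}
1. The operator $H=\Box+\Pi$ is diagonal in the basis of products of $\cos l\tau$ with the eigenfunctions of $\cL$. Its eigenvalues $d_{lj}$ equal $\lambda_j-\alpha^2l^2$, increased by $1$ on the range of $\Pi$. Choose $d\in(0,1)$, independent of $\ve$, with $|d_{lj}|\ge d$ for $l\le2$. Let $P$ be the projection onto the modes with $|d_{lj}|<d$.

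For such a mode, $\alpha l\equiv\frac34+o(1)$ modulo $1$. Then $\alpha(l\pm1)$ is close to $\frac12$ or to $0$ modulo $1$, so that $|d_{l\pm1,j'}|\ge1$ for all $j'$. Multiplication by $V_1$ changes $l$ by $\pm1$. Hence $PV_1P=0$ and $\|H^{-1}V_1P\|\le\|V_1\|_0$.

The compression of $H+V$ to the range of $1-P$ has the inverse $H^{-1}(1-P)+O(b)$. Its Schur complement is
\[
HP+b^2P\big(V_2-V_1H^{-1}V_1\big)P+O(b^3).
\]
By Lemma \ref{Vbound}, the middle term has norm $\lesssim b^2\lesssim k^2\ve$, \emph{uniformly in $k$}. By \eqref{dio}, the first term is bounded below by $k^{5/2}\ve$. Thus, for large $k$ and then small $\ve$, the inverse exists, and $\|\mathcal R\|_{L^2\to L^2}\le C/\ve$.

2. We work on $\T\times\mathbb S^{12}$, where the Sobolev norms are defined by the powers of the elliptic operator $\mathsf P=(1-\partial_\tau^2+\cL)^{1/2}$. This operator commutes with $H$, and $[\mathsf P,V]$ has order zero. Hence $Y=\mathcal Rh$ is smooth when $h$ is. For even $s$, we apply Step 1 to $\mathsf P^sY$. The Leibniz rule and interpolation yield
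\[
\|Y\|_{H^s}\le C_s\ve^{-1}\big(\|h\|_{H^s}+\|V\|_{C^1}\|Y\|_{H^{s-1}}+\|V\|_{C^s}\|Y\|_{L^2}\big).
\]
Interpolating once more, we obtain $\|Y\|_{H^s}\le C_s\ve^{-s-1}(\|h\|_{H^s}+\|V\|_{C^s}\|h\|_{L^2})$. Now $H^{s+7}\subset C^s$ in dimension $13$, and $\|h\|_{H^s}\le C_s\|h\|_s$ for even $s$, because $\cL$ maps even $C^{s+2}$ functions to even $C^s$ functions. This gives \eqref{tame}.
\end{proof}

\subsection{The iteration}

We use the standard tame calculus \cite[Part II]{Ham}. Products, smooth nonlinear functions, and composition with or inversion of diffeomorphisms near the identity satisfy estimates that are linear in the highest norm and lose a fixed number of derivatives. The same holds for their derivatives, and for multiplication of odd functions by $\tan\frac x2$ or $\cot\frac x2$. Thus $\cF$, $\phi$, $N$, $V$, and the change of coordinates are smooth tame functions of $Z$, with constants independent of $\ve$. In particular, $\|\cF(Z)\|_s\le C_s(1+\|Z\|_{s+4})$.

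\begin{lemma}[Approximate inverse]\label{inv}
There are absolute constants $\ell$, $K_1$, and $p_s$ $(s\ge0)$ with the following property. If $K\ge K_1$ and $\|Z-\Zap\|_\ell\le b^{K_1}$, there is a linear operator $\Psi(Z)$, continuous in $Z\in C^\infty$, such that
\begin{align}
\|\Psi(Z)\mathbf f\|_s&\le C_s\ve^{-p_s}\big(\|\mathbf f\|_{s+\ell}+\|Z\|_{s+\ell}\|\mathbf f\|_\ell\big),\label{Psi1}\\
\|\cF'(Z)\Psi(Z)\mathbf f-\mathbf f\|_0&\le C\|\cF(Z)\|_1\|\Psi(Z)\mathbf f\|_2\label{Psi2}
\end{align}
for all smooth $\mathbf f=(f_1,f_2,f_3)$ in the target space of $\cF$.
\end{lemma}

\begin{proof}
1. In $\cF'(Z)$, replace $L$ by $\tilde L$ and $X_+\dot\beta$ by $n_+\partial_+\dot\beta$. We invert the resulting operator exactly, so that \eqref{Psi2} follows from Lemma \ref{normal}. Write $\mathcal Ah=e^\phi h/\zeta$ and $\mathcal Bh=e^\phi h/(\zeta N)$, regarded as functions of $(\tau,\xi)$. For $\upsilon$ in the range of $\Pi$, set
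\begin{align*}
h&=\mathcal A^{-1}\mathcal R\Big\{\mathcal B\Big(f_1-2\omega\zeta_{tt}\dot\omega-\frac{g_0}{R\zeta^2}\dot\nu+y\dot\mu\Big)+\upsilon\Big\},\\
h^\sharp&=n_+^{-1}\Big(f_2-\Big(\beta_t-\frac1\alpha\Big)\dot\omega-(1+\beta_x)c'[h]\Big).
\end{align*}
Then $\Psi(Z)\mathbf f=(h,\partial_+^{-1}h^\sharp,\dot\omega,\dot\nu,\dot\mu)$ solves the modified system, provided that
\begin{equation}\label{five}
\Pi\mathcal Ah=\upsilon,\qquad\Pi h=f_3,\qquad\iint_{\T^2}h^\sharp\dd\tau\dd\xi=0 .
\end{equation}
These are five linear equations for the five scalar unknowns $(\upsilon,\dot\omega,\dot\nu,\dot\mu)$. By \eqref{dio}, $\|\partial_+^{-1}h^\sharp\|_s\le C_s\ve^{-2}\|h^\sharp\|_{s+4}$. In view of \eqref{tame}, it suffices to show that the matrix of \eqref{five} has a bounded inverse.

2. To form this matrix, $\mathcal R$ is applied to five functions. At $Z=\Zap$, their coefficients of $b^i$ have degree at most $i+1$ in $\tau$, and $V_i$ has degree at most $i$. By Lemma \ref{nonres}, $\Box_0+\Pi$ is invertible on trigonometric polynomials of degree at most $K_1+1$. Hence each of the five equations for $\Box+\Pi+V$ is solved by a polynomial in $b$, up to an error $O(b^{K_1})$. For large $\ell$, the error remains $O(b^{K_1})$ in $C^{22}$ throughout the stated ball. Take $K_1=30$. By \eqref{tame}, the exact solutions differ from these polynomials by $O(b)$ in $C^2$.

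The matrix is therefore within $O(b)$ of the one obtained for $Z=Z_*$ and $\alpha=k$. For that matrix and $\mathbf f=0$, the three conditions in \eqref{five} give in turn $\dot\nu=\dot\mu=0$, $\upsilon=0$, and $\dot\omega=0$. Thus it is invertible.
\end{proof}

\begin{lemma}[Exact solutions]\label{NM}
If $K$ is a sufficiently large absolute constant, then, for each $b\in I_\ve$, system \eqref{ext} has a smooth solution $Z(b)$ with $\|Z(b)-\Zap\|_2\le b^4$. Moreover, $Z(b)$ is continuous in $b$ with values in $C^2$.
\end{lemma}

\begin{proof}
Set $m=\ell+4$ and $h(Z)=-\Psi(Z)\cF(Z)$. Choose an absolute constant $p\ge K_1$ so that, with $B=\ve^{-p}$ and $\|Z-\Zap\|_m\le b^{K_1}$,
\begin{equation}\label{hyp}
\|\cF(Z)\|_{60m}+\|h(Z)\|_{60m}\le B(1+\|Z\|_{61m}),\qquad\|h(Z)\|_m\le B\|\cF(Z)\|_{2m}(1+\|Z\|_{2m}).
\end{equation}
Fix $K\ge600mp$. This choice affects the constants in the preceding lemmas, but not the powers of $\ve$. Let $\mathcal S_T$ be the usual smoothing operators at frequency $T$, with even kernels. Define
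\[
Z^0=\Zap,\qquad Z^{n+1}=Z^n+\mathcal S_{T_n}h(Z^n),\qquad T_n=B^{10(3/2)^n}.
\]
We claim that
\begin{equation}\label{ind}
\|\cF(Z^n)\|_0\le T_n^{-30m},\qquad1+\|Z^n\|_{61m}\le T_n^{3m}.
\end{equation}
For $n=0$, this follows from Lemma \ref{formal}. Assume \eqref{ind} up to the index $n$, and write $T=T_n$ and $h=h(Z^n)$. Interpolation gives $\|\cF(Z^n)\|_{2m}\le T^{-28m}$. Then \eqref{hyp} yields
\[
\|h\|_m\le T^{-24m},\qquad\|h-\mathcal S_Th\|_m\le CT^{-59m}\|h\|_{60m}\le T^{-55m}.
\]
In particular, $\|Z^{n+1}-Z^0\|_m\le CT_0^{-24m}\le b^{K_1}$. By Taylor's formula and \eqref{Psi2},
\[
\|\cF(Z^{n+1})\|_0\le C\big(\|\cF(Z^n)\|_1\|h\|_m+\|h\|_m^2+\|h-\mathcal S_Th\|_m\big)\le T^{-45m}.
\]
Also, $1+\|Z^{n+1}\|_{61m}\le T^{3m}+CBT^{4m}\le T^{9m/2}$. This proves \eqref{ind}.

The iterates are continuous in $b$ and converge in $C^m$, uniformly on $I_\ve$, to a zero of $\cF$. For every $s$, \eqref{Psi1} gives
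\[
1+\|Z^{n+1}\|_{s+m}\le C_{s,\ve}T_n^m(1+\|Z^n\|_{s+m}),
\]
so that $\|Z^n\|_{s+m}\le C'_{s,\ve}T_n^{3m}$. As the exponent does not depend on $s$, interpolation with $\|Z^{n+1}-Z^n\|_m\le CT_n^{-24m}$ shows convergence in every $C^s$.
\end{proof}

\section{Proof of the Main Theorems}

1. Let $Z(b)$ be given by Lemma \ref{NM}. By \eqref{mu} and \eqref{range}, its last component is a continuous function on $I_\ve$ of the form
\[
\mu(b)=-2kb\,\big(\alpha-k-a_kb^2\big)+O(b^4).
\]
The expression in parentheses is at least $\ve/2$ at the left endpoint of $I_\ve$, and at most $-2\ve$ at the right endpoint. Hence $\mu(b)=0$ for some $b\in I_\ve$ when $\ve$ is small. For this $b$, $(\zeta,\omega,\nu)$ solves \eqref{F}. Since $\ve$ can be arbitrarily small, Theorem \ref{main2} follows from Lemmas \ref{formal} and \ref{NM}.

2. A smooth even function of $x$ is a smooth function of $R(x)^2\in[0,R(\pi)^2]$. Since $\zeta-1$ is small in $C^2$, $\zeta$ and $J$ are positive. Thus $R\mapsto R\zeta$ defines a smooth periodic family of diffeomorphisms between closed balls in $\R^3$. The velocity and the function $\rho^{1/3}=S^2J^{-1/3}$ are smooth up to the boundary, where the latter has a simple zero. The velocity is not identically zero, since $\Pi(\zeta-1)=by$.

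By \eqref{Lag}, the corresponding Eulerian fields solve \eqref{EP} with the force multiplied by $1+\nu$. Therefore
\[
\big((1+\nu)^{3/2}\rho,\ (1+\nu)^{1/4}U\big)\big((1+\nu)^{1/4}t,\bx\big)
\]
solves \eqref{EP} itself. It is a pulsating star of mass $(1+\nu)^{3/2}\Mch$.

3. Consider any pulsating star. Averaging \eqref{vir} with $n=3$ over a period shows that $-E$ is the mean of $\mathcal K$, which is positive. Thus $E<0$, and \eqref{HLS} forces $M>\Mch$.

In particular, $\nu>0$ in Step 2, and the masses found there tend to $\Mch$ from above as $\ve\to0$. The scaling \eqref{scal} preserves the mass and turns the energy into any prescribed negative number. This proves Theorem \ref{main1}.\qed

\appendix
\section{Eigenvalues and Eigenfunctions of the Pulsation Operator}

Conjugation by $\sqrt D$ transforms $\cL$ into $-\partial_x^2+\mathcal Q$ on $(0,\pi)$, where $\mathcal Q=(\sqrt D)''/\sqrt D$.

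\begin{lemma}[Eigenvalues]\label{eig}
Expansion \eqref{asym} holds with $c_*<0$.
\end{lemma}

\begin{proof}
1. The Jacobi weight $\sin^4\frac x2\cos^7\frac x2$ leads in the same way to the potential
\[
\mathcal Q_{\rm Jac}=\frac1{2\sin^2\frac x2}+\frac{35}{16\cos^2\frac x2}-\frac{121}{16},
\]
with eigenvalues $j(j+\frac{11}2)$. The squares of its normalized eigenfunctions converge weakly to $1/\pi$, by Darboux's formula \cite[Theorem 8.21.8]{Sze}. The difference $\mathcal Q-\mathcal Q_{\rm Jac}$ is smooth on $[0,\pi]$, and the spectral gaps tend to infinity. First-order perturbation theory therefore gives \eqref{asym}, with
\[
\pi c_*=\int_0^\pi\Big(\mathcal Q-\mathcal Q_{\rm Jac}-\frac{121}{16}\Big)\dd x .
\]
If $h$ is odd and $2\pi$-periodic, with at most simple poles at $0$ and $\pi$, the Hadamard finite part of $\int_0^\pi h'$ vanishes. We apply this to $\cot\frac x2$, $\tan\frac x2$, $R'/R$, and $S'/S$. Using \eqref{LE}, we find
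\[
\pi c_*=\int_0^\pi\Big(4\frac{R''}R+14\frac{R'S'}{RS}+\frac{49}4\frac{S''}S\Big)\dd x
=\frac1{24}\int_0^\pi\Big(26\frac{g_0}R-49S^6\Big)\dd x .
\]

2. Rescale $S^2$ to the solution $\vartheta(\varrho)$ of $\vartheta''+2\vartheta'/\varrho+\vartheta^3=0$ with $\vartheta(0)=1$, and extend it by zero beyond its first zero. Then $c_*$ is a positive multiple of $26I_1-49I_2$, where
\[
I_1=\int_{\{\vartheta>0\}}\frac{-\vartheta'}{\varrho\sqrt\vartheta}\dd\varrho=2\int_0^\infty\frac{1-\sqrt\vartheta}{\varrho^2}\dd\varrho,\qquad I_2=\int_0^\infty\vartheta^{5/2}\dd\varrho .
\]
Since $\vartheta\le1$, the equation implies that $\vartheta\ge(1-\varrho^2/6)_+$. Hence $I_1\le\sqrt6\,\pi/6$ and $I_2\ge5\sqrt6\,\pi/32$. As $\frac{26}6<\frac{245}{32}$, we conclude that $c_*<0$.
\end{proof}

Let $\mathsf J_3$ be the Bessel function of order $3$, and set
\[
f(\eta)=48\,\eta^{-3}\mathsf J_3(\eta),\qquad A=\lim_{\eta\to\infty}\eta^7(f^2+f'^2)=\frac{2\cdot48^2}\pi,\qquad\sD=\frac{k^7D}{R(\pi)^4g_0(\pi)^7}.
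\]
Then $f''+7f'/\eta+f=0$ and $f(0)=1$. We recall the classical integrals \cite[\S6.57]{GR}:
\[
\int_0^\infty\frac{\mathsf J_n(\eta)^2}{\eta^{2n}}\dd\eta=\frac{\sqrt\pi\,\Gamma(2n)}{4^n\Gamma(2n+\frac12)\Gamma(n+\frac12)^2},\qquad
\int_0^\infty\frac{\mathsf J_n(\eta)^4}{\eta^{2n-1}}\dd\eta=\frac{\Gamma(n)\Gamma(2n)}{2\pi\,\Gamma(3n)\Gamma(n+\frac12)^2}.
\]
For $n=3$, they give
\begin{equation}\label{bessel}
\int_0^\infty f^2\dd\eta=\frac{48^2}{\Gamma(7/2)^2}\cdot\frac8{693},\qquad\frac1A\int_0^\infty\eta^7f^4\dd\eta=\frac{48^2}{\Gamma(7/2)^2}\cdot\frac1{672}.
\end{equation}

\begin{lemma}[Pointwise estimates]\label{ode}
With the weights and classes of {\rm \S3}, the following hold:
\begin{enumerate}
\item[\rm(a)] $\varphi\in[w]$. As $k\to\infty$, $\varphi\to f$ and $\sD\to|\eta|^7$ locally uniformly in $\eta=k(\pi-x)$, and
\[
\int_0^\pi\sD\varphi^2\dd x=k^{-2}\int_0^\pi\sD\varphi'^2\dd x\longrightarrow\frac{\pi A}2 .
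\]
\item[\rm(b)] Let $W\in\{w_J,w_V\}$. If $h(x)$ is smooth and even, and $(\cL-4k^2)h\in[wW]$, then $h\in[k^{-1}\|W\|_{L^1}w]$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $(\cL-\kappa^2)h=\mathsf h$ with $\kappa\in\{k,2k\}$, and put $\delta=\min\{x,\pi-x\}$. Since $|\mathcal Q|\lesssim\delta^{-2}$, the amplitude
\[
H=\Big((\sqrt Dh)^2+\kappa^{-2}\big((\sqrt Dh)'\big)^2\Big)^{1/2}
\]
satisfies
\begin{equation}\label{gron}
|H'|\lesssim k^{-1}\delta^{-2}H+k^{-1}\sqrt D\,|\mathsf h| .
\end{equation}
On $\{\delta\ge1/k\}$, the coefficient of $H$ has bounded integral. Hence any two values of $H$ there are comparable, up to an error $Ck^{-1}\|\sqrt D\,\mathsf h\|_{L^1}$. Note that $\sqrt D\,w\sim k^{-7/2}$ on this set, and $\sqrt D\,w\lesssim k^{-7/2}$ everywhere.

On $\{\delta\le1/k\}$, the rescaled equation converges to a radial Helmholtz equation in $\R^5$ or $\R^8$. A smooth solution is determined by its endpoint value through a Volterra equation. Thus its supremum and its rescaled Cauchy data at $\delta=1/k$ bound each other, up to an error $Ck^{-2}\sup|\mathsf h|$ taken near that endpoint. Once $h$ is bounded, its derivatives are bounded by elliptic estimates on balls of radius $1/k$.

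2. For $h=\varphi$, Step 1 gives $\varphi\to f$, $\varphi\in[w]$, and $H\sim k^{-7/2}$ on $\{\delta\ge1/k\}$. Moreover,
\[
D(\varphi^2+k^{-2}\varphi'^2)=H^2\big(1+O((k\delta)^{-1})\big)
\]
on this set, uniformly in $k$. By \eqref{gron}, the relative variation of $H$ on $\{\delta\ge\eta_0/k\}$ is at most $C/\eta_0$. Letting $k\to\infty$ and then $\eta_0\to\infty$, we see that the mean of $\sD(\varphi^2+k^{-2}\varphi'^2)$ tends to $A$. Its two summands have equal integrals, by \eqref{y}. This proves (a). It also shows that the $L^2$-normalized eigenfunctions $\varphi_j$ satisfy $\sqrt D\,|\varphi_j|\le C$, uniformly in $j$.

3. By \eqref{asym}, the distance from $2k$ to the eigenfrequencies tends to $\frac14$. Expanding $h$ in the $\varphi_j$, we obtain
\[
\|h\|_{L^2}^2+k^{-2}\|h'\|_{L^2}^2\lesssim\|\sqrt D\,\mathsf h\|_{L^1}^2\sum_j\frac{1+k^{-2}\lambda_j}{(\lambda_j-4k^2)^2}\lesssim k^{-2}\|\sqrt D\,\mathsf h\|_{L^1}^2 .
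\]
Thus $H\lesssim k^{-9/2}\|W\|_{L^1}$ at some point of $[1,2]$. Since $W\lesssim1$ and $\|W\|_{L^1}\gtrsim k^{-1}$, assertion (b) follows from Step 1.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bam} Bambusi D. Lyapunov center theorem for some nonlinear PDE's: a simple proof, \textit{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} \textbf{29} (2000), 823--837.

\bibitem{BB} Berti M.; Bolle P. Cantor families of periodic solutions for completely resonant nonlinear wave equations, \textit{Duke Math. J.} \textbf{134} (2006), 359--419.

\bibitem{CG} Carrier G. F.; Greenspan H. P. Water waves of finite amplitude on a sloping beach, \textit{J. Fluid Mech.} \textbf{4} (1958), 97--109.

\bibitem{Cha} Chandrasekhar S. \textit{An Introduction to the Study of Stellar Structure}, University of Chicago Press, Chicago, 1939.

\bibitem{CL} Chen G.; Lin Z. Collapse of white dwarfs above the Chandrasekhar mass, arXiv:2609.34075.

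\bibitem{CHWY} Chen G.-Q.; He L.; Wang Y.; Yuan D. Global solutions of the compressible Euler-Poisson equations with large initial data of spherical symmetry, \textit{Comm. Pure Appl. Math.} \textbf{77} (2024), 2947--3025; arXiv:2101.03597.

\bibitem{CHLWW} Chen G.-Q.; Huang F.; Li T.; Wang W.; Wang Y. Global finite-energy solutions of the compressible Euler-Poisson equations for general pressure laws with spherical symmetry, arXiv:2305.12615.

\bibitem{CCL} Cheng M.; Cheng X.; Lin Z. Expanding solutions near unstable Lane-Emden stars, arXiv:2305.10218.

\bibitem{CW} Craig W.; Wayne C. E. Newton's method and periodic solutions of nonlinear wave equations, \textit{Comm. Pure Appl. Math.} \textbf{46} (1993), 1409--1498.

\bibitem{DLYY} Deng Y.; Liu T.-P.; Yang T.; Yao Z. Solutions of Euler-Poisson equations for gaseous stars, \textit{Arch. Ration. Mech. Anal.} \textbf{164} (2002), 261--285.

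\bibitem{Edd} Eddington A. S. On the pulsations of a gaseous star and the problem of the Cepheid variables, I, \textit{Mon. Not. R. Astron. Soc.} \textbf{79} (1918), 2--22.

\bibitem{FL} Fu C.-C.; Lin S.-S. On the critical mass of the collapse of a gaseous star in spherically symmetric and isentropic motion, \textit{Japan J. Indust. Appl. Math.} \textbf{15} (1998), 461--469.

\bibitem{GW} Goldreich P.; Weber S. Homologously collapsing stellar cores, \textit{Astrophys. J.} \textbf{238} (1980), 991--997.

\bibitem{GR} Gradshteyn I. S.; Ryzhik I. M. \textit{Table of Integrals, Series, and Products}, 7th ed., Academic Press, Amsterdam, 2007.

\bibitem{GHJ} Guo Y.; Had\v zi\'c M.; Jang J. Continued gravitational collapse for Newtonian stars, \textit{Arch. Ration. Mech. Anal.} \textbf{239} (2021), 431--552.

\bibitem{HJ} Had\v zi\'c M.; Jang J. Nonlinear stability of expanding star solutions of the radially symmetric mass-critical Euler-Poisson system, \textit{Comm. Pure Appl. Math.} \textbf{71} (2018), 827--891.

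\bibitem{Ham} Hamilton R. S. The inverse function theorem of Nash and Moser, \textit{Bull. Amer. Math. Soc.} \textbf{7} (1982), 65--222.

\bibitem{IPT} Iooss G.; Plotnikov P. I.; Toland J. F. Standing waves on an infinitely deep perfect fluid under gravity, \textit{Arch. Ration. Mech. Anal.} \textbf{177} (2005), 367--478.

\bibitem{Jan} Jang J. Time-periodic approximations of the Euler-Poisson system near Lane-Emden stars, \textit{Anal. PDE} \textbf{9} (2016), 1043--1078.

\bibitem{LY} Lieb E. H.; Yau H.-T. The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics, \textit{Commun. Math. Phys.} \textbf{112} (1987), 147--174.

\bibitem{Mak92} Makino T. Blowing up solutions of the Euler-Poisson equation for the evolution of gaseous stars, \textit{Transport Theory Statist. Phys.} \textbf{21} (1992), 615--624.

\bibitem{Mak15} Makino T. On spherically symmetric motions of a gaseous star governed by the Euler-Poisson equations, \textit{Osaka J. Math.} \textbf{52} (2015), 545--580.

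\bibitem{Sch} Schmidt W. M. On badly approximable numbers and certain games, \textit{Trans. Amer. Math. Soc.} \textbf{123} (1966), 178--199.

\bibitem{Sze} Szeg\H o G. \textit{Orthogonal Polynomials}, 4th ed., American Mathematical Society, Providence, 1975.

\bibitem{TY} Temple B.; Young R. The nonlinear theory of sound, arXiv:2305.15623.

\bibitem{Zeh} Zehnder E. Generalized implicit function theorems with applications to some small divisor problems, I, \textit{Comm. Pure Appl. Math.} \textbf{28} (1975), 91--140.

\end{thebibliography}

\end{document}
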